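\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title{The Condition for Two-Way Post-Processing to Produce a Secret Key in the BB84 and Six-State Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic question in quantum key distribution is how much noise a protocol can tolerate.
With two-way classical post-processing, the BB84 and six-state protocols produce a key at error rates below $20\%$ and $27.6\%$, respectively, whereas the known attacks exclude a key only from $25\%$ and $33.3\%$.
Several families of post-processing have been shown to stop at the lower values, but these results do not cover general post-processing.

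We close both gaps: the thresholds are exactly $1/5$ and $(5-\sqrt5)/10$.
More generally, we give a necessary and sufficient condition for key agreement over qubit channels whose environment learns the modulo-sum of the sent and received bits, and over depolarizing channels of any dimension.
For the direct part, as in the analysis of the modulo-sum problem by Tsujino and Watanabe, we use adjacent parities and joint types to reduce the sign of a multi-letter rate to a comparison of exponents.
When the comparison fails, we show that the eavesdropper is less noisy than an erasure channel with the same exponent, and this excludes even one secret bit.
The converse assumes that the sender announces her bases, and it allows arbitrary quantum processing by the receiver.
\end{abstract}

\section{Introduction}
Quantum key distribution began with the protocol of Bennett and Brassard (BB84) \cite{BB84}, and Bru\ss\ later studied its six-state variant \cite{Bruss}.
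In both protocols, Alice sends bits encoded in conjugate bases, the bases are announced, and Alice and Bob distill a key by public discussion.
Shor and Preskill proved that BB84 with one-way discussion tolerates an error rate of $11\%$ \cite{SP}, and a cloning attack shows that one-way discussion fails beyond $14.6\%$ \cite{Fuchs}.

Interaction helps, as Maurer had found for classical sources with his repetition protocol, now called advantage distillation \cite{Maurer}.
Gottesman and Lo used two-way discussion to reach $18.9\%$ for BB84 and $26.4\%$ for the six-state protocol \cite{GL}.
Chau raised these values to $20\%$ and $27.6\%$ \cite{Chau}.
In the other direction, intercept-and-resend attacks exclude a key from $25\%$ and $33.3\%$ \cite{GL}.

There have been many attempts to close these gaps.
Ac\'in \emph{et al.} and Bae and Ac\'in showed that Chau's values are the limit of standard advantage distillation followed by one-way discussion, and computed the corresponding limits in higher dimensions \cite{Acin,BA}.
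Adding local noise did not move these values \cite{BA,KBR}.
Myhr, Renes, Doherty, and L\"utkenhaus related them to symmetric extensions and found no improvement from more general linear codes \cite{MRDL}.
Khatri and L\"utkenhaus gave numerical evidence that no key exists inside the six-state gap \cite{KL}.
To the best of our knowledge, no converse for general post-processing has been proved inside either gap.

Recently, Tsujino and Watanabe settled a threshold problem in distributed source coding \cite{TW}.
They let two encoders describe the XORs of adjacent bits in a long block, so that only four pairs of sequences remain possible.
The method of types then reduces the sign of an exponentially small rate gain to a comparison of divergences.
The comparison fails exactly when a degradation order holds, and that order gives a matching converse.

The direct part of our theorem uses the same adjacent XORs.
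The same four pairs arise, and the sign of the key rate is again decided by exponents.
Our converse rests on an order between two channels with the same exponent.
If the eavesdropper has to distinguish two pure states with overlap $c$, her uncertainty about an $m$-fold repetition decays as $c^{2m}$.
This is the behavior of an erasure channel with erasure probability $c^2$.
She cannot simulate that channel, since unambiguous discrimination fails with probability at least $c$.
We prove that she is nevertheless at least as well informed as its output, for every code and every block length.
This gives a converse at precisely the point where the exponents cross.

Several ingredients are due to others.
For Pauli channels, the direct part of our theorem is the known advantage distillation condition \cite{Chau,Acin,BA}.
For a classical eavesdropper, Gohari, G\"unl\"u, and Kramer obtained the analogous sufficient condition for asymmetric sources \cite{GGK}.
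Replacing the eavesdropper by a less informed auxiliary receiver is the method of Gohari and Anantharam \cite{GA}, which also underlies the recent construction of classical bound information \cite{PGR}.
The less noisy order was related to $\chi^2$-divergences in \cite{MP}, and Zhu and Wang used non-positive liftings of observables to prove that certain one-way capacities vanish \cite{ZW}.
Lemma~\ref{lem:compare} below is a criterion of that kind.
Our contribution is an explicit non-positive measurement that attains the exponent $c^2$, and the exact two-way thresholds that follow from it.

\section{Preparations}
All Hilbert spaces and alphabets are finite, and $\log$ denotes the binary logarithm.
We write $H(\cdot|\cdot)$, $I(\cdot\wedge\cdot)$, and $D(\cdot\|\cdot)$ for conditional entropy, mutual information, and relative entropy, classical or quantum, and $h(\cdot)$ for the binary entropy.
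For a unit vector $\ket\psi$, we put $\psi=\ket\psi\bra\psi$.
Sequences are written in boldface, and $\bar{\bm x}$ is the bitwise complement of $\bm x$.

Alice has a finite set of orthonormal bases, labeled by $s$.
In each use of the channel she chooses $s$ and sends the $x$th vector of that basis.
Eve holds the environment of the channel, so that Bob and Eve receive a pure state $\ket{\psi_{s,x}}\in\mathcal H_B\otimes\mathcal H_E$.

A \emph{protocol} consists of $n$ channel uses and finitely many public messages, in any order.
Alice's choices may depend on her private randomness and on earlier messages.
Bob may store his systems and apply arbitrary joint quantum operations to them.
The only requirement is that the public transcript $F$ eventually contains the sequence $\bm s$ of Alice's bases.
At the end, Alice and Bob output $K_A$ and $K_B$.

For every protocol, there are numbers $a_{f,k}(\bm x)\ge0$ and operators $\Lambda_{f,k'}\ge0$ on $\mathcal H_B^{\otimes n}$ such that Eve's unnormalized state on the event $(F,K_A,K_B)=(f,k,k')$ is
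\begin{equation}\label{eq:rect}
\rho^{f,k,k'}=\sum_{\bm x}a_{f,k}(\bm x)\,\tr_B\big[(\Lambda_{f,k'}\otimes I)\,\psi_{\bm s,\bm x}\big],
\qquad \psi_{\bm s,\bm x}=\bigotimes_{i=1}^n\psi_{s_i,x_i}.
\end{equation}
To see this, fix all public and private outcomes.
Alice's moves contribute a product of conditional probabilities that depends only on $f$ and her private data.
Bob's moves contribute a product $L$ of Kraus operators that depends only on $f$ and his private outcomes.
Summing the first factor and $L^\dagger L$ over the respective private data gives \eqref{eq:rect}.

We say that a protocol produces an $(\ell,\varepsilon)$-key if $K_A,K_B\in\{0,1\}^\ell$ and
\[
\Pr\{K_A\ne K_B\}\le\varepsilon,\qquad
\tfrac12\big\|\rho_{K_AFE}-2^{-\ell}I\otimes\rho_{FE}\big\|_1\le\varepsilon ,
\]
where $E$ denotes all of Eve's systems.
A rate $R$ is achievable if there are $(\ell_n,\varepsilon_n)$-keys with $\varepsilon_n\to0$ and $\liminf_n\ell_n/n\ge R$.
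We use two known achievability results.

\begin{proposition}[Devetak and Winter \cite{DW}]\label{prop:DW}
If Alice, Bob, and Eve share independent copies of a state $\rho_{XBE}$ with $X$ classical, then a key rate of $H(X|E)-H(X|B)$ per copy is achievable by one-way discussion.
\end{proposition}

\begin{proposition}[Chau \cite{Chau}]\label{prop:Chau}
With two-way classical post-processing, BB84 yields a key secure against general attacks at every error rate below $1/5$.
The six-state protocol does so at every error rate below $(5-\sqrt5)/10$.
\end{proposition}

Now let the input and output be qubits.
We call a basis \emph{parity-revealing} if, in a suitable orthonormal basis of $\mathcal H_B$,
\begin{equation}\label{eq:form}
\ket{\psi_x}=\sum_{y\in\{0,1\}}\sqrt{\theta_{xy}}\,\ket y\ket{\phi_{xy}},\qquad x\in\{0,1\},
\end{equation}
where the $\ket{\phi_{xy}}$ are unit vectors, and $\ket{\phi_{00}},\ket{\phi_{11}}$ are orthogonal to $\ket{\phi_{01}},\ket{\phi_{10}}$.
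Here we have dropped the label $s$, and $\theta_{xy}$ is the probability that Bob observes $y$ when $x$ is sent.
If $\theta_{xy}=0$, we choose $\ket{\phi_{xy}}$ orthogonal to the other vectors, enlarging $\mathcal H_E$ if necessary.
Thus Eve learns $X\oplus Y$, and her remaining uncertainty is described by
\[
c_0=|\langle\phi_{00}|\phi_{11}\rangle|,\qquad c_1=|\langle\phi_{01}|\phi_{10}\rangle| .
\]

For example, a Pauli channel with probabilities $(p_I,p_X,p_Y,p_Z)$ maps the $Z$ basis to
\begin{equation}\label{eq:pauli}
\ket{\psi_x}=\ket x\big(\sqrt{p_I}\ket I+(-1)^x\sqrt{p_Z}\ket Z\big)
+\ket{\bar x}\big(\sqrt{p_X}\ket X+i(-1)^x\sqrt{p_Y}\ket Y\big).
\end{equation}
This is of the form \eqref{eq:form}.
The same holds for the $X$ and $Y$ bases, with the roles of $p_X,p_Y,p_Z$ permuted.

\section{Main Result}
\subsection{Statement of Results}

\begin{theorem}\label{thm:main}
Suppose that each of Alice's bases is parity-revealing.
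If some basis satisfies
\begin{equation}\label{cond}
c_0^2\sqrt{\theta_{00}\theta_{11}}>\sqrt{\theta_{01}\theta_{10}}
\quad\text{or}\quad
c_1^2\sqrt{\theta_{01}\theta_{10}}>\sqrt{\theta_{00}\theta_{11}},
\end{equation}
then a positive key rate is achievable.
If no basis satisfies \eqref{cond}, then every protocol obeys
\begin{equation}\label{eq:nokey}
H(K_A|E,F=f)\le H(K_A|K_B,F=f)
\end{equation}
for every transcript $f$ of positive probability.
In that case no protocol, of any length, produces an $(\ell,1/20)$-key with $\ell\ge1$.
\end{theorem}

Inequality \eqref{eq:nokey} says that Eve knows Alice's output at least as well as Bob's output reveals it.
Since it holds for each transcript, the conclusion persists after conditioning on any public event, however rare.
In particular, it applies to a protocol that may abort, conditioned on its not aborting.

\begin{corollary}\label{cor:qkd}
The threshold error rate under two-way post-processing is exactly $1/5$ for BB84 and exactly $(5-\sqrt5)/10\approx27.64\%$ for the six-state protocol.
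At every error rate $q$ from the threshold up to $1/2$, there is a memoryless attack against which no post-processing produces a key.
\end{corollary}

\begin{proof}
Achievability is Proposition~\ref{prop:Chau}.
For a Pauli channel with error rate $q=p_X+p_Y$ in the $Z$ basis, \eqref{eq:pauli} turns \eqref{cond} into
\begin{equation}\label{cond:pauli}
\max\{(p_I-p_Z)^2,\ (p_X-p_Y)^2\}>q(1-q).
\end{equation}

Against BB84, let Eve use $(p_I,p_X,p_Y,p_Z)=(1-2q,q,0,q)$, which treats the $X$ and $Z$ bases alike.
For $1/5\le q\le1/2$ we have $q^2\le q(1-q)$ and
\[
(1-3q)^2-q(1-q)=(5q-1)(2q-1)\le0 .
\]
Against the six-state protocol, let her use $(1-3q/2,q/2,q/2,q/2)$.
Then \eqref{cond:pauli} reads $5q^2-5q+1>0$ in each basis, which is false for $(5-\sqrt5)/10\le q\le1/2$.
In both cases Theorem~\ref{thm:main} excludes a key.
\end{proof}

Both attacks give uniformly random outcomes when the bases of Alice and Bob differ.
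Hence the complete measurement statistics cannot distinguish them from depolarizing noise.
For $q<1/4$ and $q<1/3$, respectively, the two channels have entanglement fidelity above $1/2$, so they allow entanglement distillation \cite{BBPSSW}.
Throughout both gaps, therefore, quantum processing at both ends yields a key, while quantum processing by Bob alone does not.

The method also applies in higher dimensions.

\begin{theorem}\label{thm:qudit}
Consider the depolarizing channel $\rho\mapsto v\rho+(1-v)I/d$ on $\mathbb C^d$, where $d\ge2$ and $0\le v\le1$.
Let $q=(1-v)(d-1)/d$ be its symbol error rate.
For any nonempty finite set of bases, a positive key rate is achievable if and only if
\begin{equation}\label{cond:qudit}
\frac{q}{(d-1)(1-q)}<\frac{3-\sqrt5}{2}.
\end{equation}
When \eqref{cond:qudit} fails, every protocol obeys \eqref{eq:nokey}.
\end{theorem}

Thus the advantage distillation threshold computed in \cite{BA} for $d+1$ mutually unbiased bases is optimal as well.
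For $d=2$, the theorem shows that adding further bases to the six-state protocol cannot raise its threshold.

\subsection{Proof}
We prove Theorem~\ref{thm:main} here and Theorem~\ref{thm:qudit} in Appendix~\ref{app:qudit}.

We begin with the direct part.
Relabeling Bob's outcomes exchanges the two inequalities in \eqref{cond}, so we may assume that some basis satisfies the first.
Then $\theta_{00}\theta_{11}>0$, and
\begin{equation}\label{eq:t}
t:=\sqrt{\frac{\theta_{01}\theta_{10}}{\theta_{00}\theta_{11}}}<c_0^2 .
\end{equation}
Alice sends uniform bits in this basis, and Bob measures in the basis of \eqref{eq:form}.
Let $P_{XY}(x,y)=\theta_{xy}/2$.
For each block of even length $m$, they publish the auxiliary variables of \cite{TW},
\[
U_i=X_i\oplus X_{i+1},\qquad V_i=Y_i\oplus Y_{i+1},\qquad 1\le i<m .
\]
The pairs $(\bm x,\bm y)$, $(\bm x,\bar{\bm y})$, $(\bar{\bm x},\bm y)$, and $(\bar{\bm x},\bar{\bm y})$ are the only ones consistent with a given $(\bm U,\bm V)$.
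Their joint types have equal entropies.
Hence their probabilities are proportional to $2^{-mD(Q\|P_{XY})}$, where $Q$ runs over the four types.

As in \cite{TW}, the relevant type is invariant under flipping both sequences.
Let $Q^*$ be the uniform distribution on $\{(0,0),(1,1)\}$, and let $Q^\circ$ be the uniform distribution on $\{(0,1),(1,0)\}$.
A block is \emph{accepted} if one of its four pairs has joint type $Q^*$.
This event, denoted by $\mathcal A$, is determined by $(\bm U,\bm V)$ and has positive probability.
Put $X'=X_1$ on $\mathcal A$ and $X'=0$ otherwise.
By Proposition~\ref{prop:DW}, the rate $C^{(m)}/m$ is achievable, where
\[
C^{(m)}=H(X'|E,\bm U,\bm V)-H(X'|Y_1,\bm U,\bm V).
\]

\begin{lemma}\label{lem:type}
Let $\delta_m=t^m/(1+t^m)$. Then
\[
C^{(m)}\ge\Pr(\mathcal A)\left[\frac{(1-\delta_m)\,c_0^{2m}}{2\ln2}-h(\delta_m)\right].
\]
\end{lemma}

The proof is in Appendix~\ref{app:type}.
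We have $\delta_m\le1/2$, and $h(\delta_m)\le t^m\log(e/t^m)$, where the bound is read as $0$ if $t=0$.
Hence \eqref{eq:t} gives $C^{(m)}>0$ for all sufficiently large even $m$.
In terms of divergences, the deciding comparison is
\[
D(Q^\circ\|P_{XY})-D(Q^*\|P_{XY})>\log\frac1{c_0^2}.
\]

We turn to the converse, in which we replace Eve by an erasure channel with erasure probability $c_0^2$.
No physical measurement does this in general, so we drop positivity and keep an orthogonality property.
A \emph{signed measurement} for a basis is a finite family $\{M_j\}$ of Hermitian operators on $\mathcal H_E$ such that
\begin{equation}\label{eq:signed}
\sum_jM_j=I,\qquad \tr_E[M_j\psi_xM_{j'}]=0\quad\text{for all $x$ and all $j\ne j'$}.
\end{equation}
We put $\omega_{x,j}=\tr_E[M_j\psi_xM_j]$, which is a positive semidefinite operator on $\mathcal H_B$.
The signed measurement is \emph{decoupling} if there are a stochastic matrix $T(r|j)$, numbers $\alpha_r(x)\ge0$, and operators $\beta_r\ge0$ such that
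\begin{equation}\label{eq:decouple}
\sum_jT(r|j)\,\omega_{x,j}=\alpha_r(x)\,\beta_r\qquad\text{for all $x$ and $r$}.
\end{equation}
In words, Bob's system is independent of Alice's letter given a randomized function of the outcome.

Although Eve cannot observe this outcome, it carries no more information than she has.

\begin{lemma}\label{lem:compare}
Let $\sum_k\ket k\bra k\otimes\rho_k$ be a state of a classical variable $K$ and a system $E$.
Let $\{M_j\}$ be Hermitian operators with $\sum_jM_j=I$ and $\tr[M_j\rho_kM_{j'}]=0$ for all $k$ and all $j\ne j'$.
Then $p(k,j)=\tr[M_j\rho_kM_j]$ is the distribution of a pair $(K,J)$, and
\[
H(K|E)\le H(K|J).
\]
\end{lemma}

Property \eqref{eq:signed} is preserved by tensor products and by the operations in \eqref{eq:rect}.
This reduces the converse to a single-letter construction.

\begin{lemma}\label{lem:protocol}
If each of Alice's bases has a decoupling signed measurement, then every protocol obeys \eqref{eq:nokey}.
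\end{lemma}

\begin{lemma}\label{lem:exist}
A parity-revealing basis that violates \eqref{cond} has a decoupling signed measurement.
\end{lemma}

These three lemmas are proved in Appendices~\ref{app:compare}, \ref{app:protocol}, and \ref{app:exist}.
If no basis satisfies \eqref{cond}, the last two lemmas give \eqref{eq:nokey}.

It remains to exclude an $(\ell,\varepsilon)$-key with $\ell\ge1$ and $\varepsilon=1/20$.
Averaging \eqref{eq:nokey} over $f$ and applying Fano's inequality, we get
\[
H(K_A|E,F)\le H(K_A|K_B)\le\varepsilon\ell+h(\varepsilon).
\]
By \cite[Lemma 2]{Winter}, the conditional entropies $H(A|B)$ of two states at trace distance at most $\varepsilon$ differ by at most $2\varepsilon\log\dim A+(1+\varepsilon)h(\varepsilon/(1+\varepsilon))$.
The secrecy condition therefore gives
\[
H(K_A|E,F)\ge(1-2\varepsilon)\ell-(1+\varepsilon)h\Big(\frac{\varepsilon}{1+\varepsilon}\Big).
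\]
For $\varepsilon=1/20$, the two bounds imply $0.85\,\ell\le0.58$, which is false for $\ell\ge1$.
This completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}
We determined the error rates at which the BB84 and six-state protocols can produce a key with two-way post-processing.
Adjacent parities and a flip-invariant joint type reduce achievability to a comparison of two exponents.
When that comparison fails, a signed measurement shows that the eavesdropper dominates an erasure channel with the same exponent, and no protocol succeeds.
Long repetition codes are therefore optimal as far as the threshold is concerned.

Two questions are left open.
First, we have not determined the key capacity below the threshold.
Second, our signed measurement depends on Alice's basis, so the converse does not cover schemes in which she keeps her bases secret, such as schemes that replace the usual sifting step.
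Whether those schemes can tolerate more noise is a natural next problem.

\appendix
\subsection{Proof of Lemma \ref{lem:type}}\label{app:type}
Rejected blocks contribute nothing to $C^{(m)}$.
Fix an accepted value of $(\bm U,\bm V)$.
The four possible pairs are $(\bm x,\bm x)$ and $(\bar{\bm x},\bar{\bm x})$, of type $Q^*$, and $(\bm x,\bar{\bm x})$ and $(\bar{\bm x},\bm x)$, of type $Q^\circ$, where $\bm x$ has $m/2$ ones.
Since
\[
D(Q^*\|P_{XY})=-\tfrac12\log(\theta_{00}\theta_{11}),\qquad
D(Q^\circ\|P_{XY})=-\tfrac12\log(\theta_{01}\theta_{10}),
\]
their probabilities are in the ratio $1:1:t^m:t^m$.
Hence $X_1$ is uniform, and $Z=X_1\oplus Y_1$ is independent of $X_1$ with $\Pr\{Z=1\}=\delta_m$.
In particular, $H(X_1|Y_1)=h(\delta_m)$.

Given $Z=0$, Eve holds one of two equally likely pure states with overlap $c_0^m$.
Their average has eigenvalues $(1\pm c_0^m)/2$.
Conditioning on $Z$ does not increase the entropy, and the conditional entropy of a classical variable is nonnegative.
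Therefore
\[
H(X_1|E)\ge(1-\delta_m)\Big[1-h\Big(\frac{1+c_0^m}{2}\Big)\Big]\ge\frac{(1-\delta_m)\,c_0^{2m}}{2\ln2},
\]
where the last step is Pinsker's inequality.
Averaging over the accepted values proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:compare}}\label{app:compare}
We use natural logarithms in this proof.
Summing $\tr[M_j\rho_kM_{j'}]$ over $j'$ gives $p(k,j)=\tr[\rho_kM_j]$.
These numbers are nonnegative by definition, and $\sum_jp(k,j)=\tr\rho_k$.
For real numbers $g_j$ and $G=\sum_jg_jM_j$, the hypothesis gives
\begin{equation}\label{eq:moments}
\tr[\rho_kG]=\sum_jp(k,j)\,g_j,\qquad \tr[\rho_kG^2]=\sum_jp(k,j)\,g_j^2 .
\end{equation}

Fix $k$ with $\tr\rho_k>0$.
Let $\rho=\rho_k/\tr\rho_k$ and $\tau=\sum_l\rho_l$.
Let $P$ be the law of $J$ given $K=k$, and let $R$ be the law of $J$.
It suffices to prove
\begin{equation}\label{eq:goal}
D(\rho\|\tau)\ge D(P\|R),
\end{equation}
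because averaging over $k$ then gives $I(K\wedge E)\ge I(K\wedge J)$.

For $0\le u<1$, put
\[
\Delta=\rho-\tau,\qquad \tau_u=\tau+u\Delta,\qquad R_u=R+u(P-R).
\]
The operator $\tau_u$ has the same support as $\tau$, and $\Delta$ is supported there.
Likewise, $R_u$ has the same support as $R$, and $P$ is supported there.
Work in an eigenbasis of $\tau_u$, with eigenvalues $\lambda_a$.
Then
\begin{equation}\label{eq:second}
\frac{d^2}{du^2}D(\tau_u\|\tau)
=\sum_{\lambda_a,\lambda_b>0}|\Delta_{ab}|^2\,\frac{\ln\lambda_a-\ln\lambda_b}{\lambda_a-\lambda_b}
\ge\sum_{\lambda_a,\lambda_b>0}\frac{2|\Delta_{ab}|^2}{\lambda_a+\lambda_b}.
\end{equation}
Here the quotient means $1/\lambda_a$ when $\lambda_a=\lambda_b$, and the inequality holds because the logarithmic mean is at most the arithmetic mean.

For every Hermitian $G$, completing the square in each matrix entry gives
\[
2\tr[\Delta G]-\tr[\tau_uG^2]
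=\sum_{a,b}\Big(2\operatorname{Re}\big(\Delta_{ab}\overline{G_{ab}}\big)-\frac{\lambda_a+\lambda_b}{2}|G_{ab}|^2\Big)
\le\sum_{\lambda_a,\lambda_b>0}\frac{2|\Delta_{ab}|^2}{\lambda_a+\lambda_b}.
\]
This is the usual variational bound for the quantum Fisher information; see \cite{BC}.
Take $G=\sum_jg_jM_j$, with $g_j=(P(j)-R(j))/R_u(j)$ on the support of $R$ and $g_j=0$ elsewhere.
By \eqref{eq:moments} and linearity, the left-hand side equals
\[
\sum_{j:\,R(j)>0}\frac{(P(j)-R(j))^2}{R_u(j)}=\frac{d^2}{du^2}D(R_u\|R).
\]
Together with \eqref{eq:second}, this shows that $u\mapsto D(\tau_u\|\tau)-D(R_u\|R)$ is convex.
The function and its first derivative vanish at $u=0$, so it is nonnegative.
Letting $u\to1$ proves \eqref{eq:goal}. \qed

\subsection{Proof of Lemma \ref{lem:protocol}}\label{app:protocol}
Fix a transcript $f$, which fixes the bases $\bm s$.
Drop $f$ from the notation in \eqref{eq:rect}, and divide $a_k$ by $\Pr\{F=f\}$.
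At position $i$, use the signed measurement of the basis $s_i$, and put
\[
M_{\bm j}=\bigotimes_iM_{j_i},\qquad \omega_{\bm x,\bm j}=\bigotimes_i\omega_{x_i,j_i}.
\]
By \eqref{eq:signed}, $\tr_E[M_{\bm j}\psi_{\bm s,\bm x}M_{\bm j'}]$ equals $\omega_{\bm x,\bm j}$ if $\bm j=\bm j'$ and vanishes otherwise.
Since $\Lambda_{k'}$ acts only on Bob's systems, \eqref{eq:rect} gives $\tr[M_{\bm j}\rho^{k,k'}M_{\bm j'}]=0$ for $\bm j\ne\bm j'$, and
\[
p(k,k',\bm j):=\tr[M_{\bm j}\rho^{k,k'}M_{\bm j}]
=\sum_{\bm x}a_k(\bm x)\tr[\Lambda_{k'}\omega_{\bm x,\bm j}]\ge0 .
\]
Because $\sum_{\bm j}M_{\bm j}=I$, we have $\sum_{\bm j}p(k,k',\bm j)=\tr\rho^{k,k'}$.
Thus $p$ defines a triple $(K_A,K_B,\bm J)$ in which $(K_A,K_B)$ has its actual law.
Lemma~\ref{lem:compare}, applied to $\rho_k=\sum_{k'}\rho^{k,k'}$, yields $H(K_A|E)\le H(K_A|\bm J)$.

Now obtain $\bm R$ by passing each $J_i$ independently through the stochastic matrix of the basis $s_i$.
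By \eqref{eq:decouple},
\[
\Pr\{K_A=k,K_B=k',\bm R=\bm r\}
=\Big(\sum_{\bm x}a_k(\bm x)\prod_i\alpha_{r_i}(x_i)\Big)\,
\tr\Big[\Lambda_{k'}\bigotimes_i\beta_{r_i}\Big].
\]
The first factor does not depend on $k'$, and the second does not depend on $k$.
Hence $K_A$ and $K_B$ are independent given $\bm R$, and
\[
H(K_A|E)\le H(K_A|\bm J)\le H(K_A|\bm R)=H(K_A|\bm R,K_B)\le H(K_A|K_B).
\]
All of these quantities are conditioned on $F=f$, so this is \eqref{eq:nokey}. \qed

\subsection{Proof of Lemma \ref{lem:exist}}\label{app:exist}
By \eqref{eq:form}, $\tr_E\psi_x=\diag(\theta_{x0},\theta_{x1})$.
If $\theta_{00}\theta_{11}=\theta_{01}\theta_{10}$, these two states coincide, and the single operator $I$ is a decoupling signed measurement.
Otherwise, relabel Bob's outcomes so that $\theta_{00}\theta_{11}>\theta_{01}\theta_{10}$, and define $t$ as in \eqref{eq:t}.
Since \eqref{cond} fails, $c_0^2\le t<1$.

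Let $\Pi$ be the projection onto the span of $\ket{\phi_{00}}$ and $\ket{\phi_{11}}$, and set
\begin{equation}\label{eq:M}
M_0=\Pi-\phi_{11},\qquad M_1=\Pi-\phi_{00},\qquad M_*=I-M_0-M_1 .
\end{equation}
The operator $M_*$ has eigenvalues $\pm c_0$ on the range of $\Pi$, so it is not positive unless $c_0=0$.
With $\gamma=\langle\phi_{11}|\phi_{00}\rangle$, we compute
\begin{align*}
M_0\ket{\psi_0}&=\sqrt{\theta_{00}}\,\ket0\big(\ket{\phi_{00}}-\gamma\ket{\phi_{11}}\big),\\
M_1\ket{\psi_0}&=0,\\
M_*\ket{\psi_0}&=\gamma\sqrt{\theta_{00}}\,\ket0\ket{\phi_{11}}+\sqrt{\theta_{01}}\,\ket1\ket{\phi_{01}} .
\end{align*}
The vectors $\ket{\phi_{00}}-\gamma\ket{\phi_{11}}$, $\ket{\phi_{11}}$, and $\ket{\phi_{01}}$ are mutually orthogonal, and the first has squared norm $1-c_0^2$.
Hence \eqref{eq:signed} holds for $x=0$.
The case $x=1$ follows by exchanging $0$ and $1$.
We obtain
\begin{align*}
\omega_{0,0}&=(1-c_0^2)\theta_{00}\ket0\bra0, & \omega_{0,1}&=0, & \omega_{0,*}&=\diag(c_0^2\theta_{00},\ \theta_{01}),\\
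\omega_{1,1}&=(1-c_0^2)\theta_{11}\ket1\bra1, & \omega_{1,0}&=0, & \omega_{1,*}&=\diag(\theta_{10},\ c_0^2\theta_{11}).
\end{align*}

Let $T$ change each of the outcomes $0$ and $1$ into $*$ with probability $(t-c_0^2)/(1-c_0^2)$, and otherwise leave the outcome unchanged.
Each of the outputs $r=0$ and $r=1$ occurs for only one value of $x$, so \eqref{eq:decouple} holds for them.
For $r=*$, the left-hand side of \eqref{eq:decouple} is
\[
\diag(t\theta_{00},\ \theta_{01})\quad\text{for }x=0,\qquad
\diag(\theta_{10},\ t\theta_{11})\quad\text{for }x=1 .
\]
Since $t^2\theta_{00}\theta_{11}=\theta_{01}\theta_{10}$, these are nonnegative multiples of one positive semidefinite operator. \qed

\subsection{Proof of Theorem \ref{thm:qudit}}\label{app:qudit}
Put $w=1-q$, $t=q/((d-1)(1-q))$, and $c=1-t$.
Then $wt=(1-v)/d$ and $wc=v$.
Condition \eqref{cond:qudit} is equivalent to $c^2>t$.

The channel is unitarily covariant, so in any of Alice's bases we may write
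\begin{equation}\label{eq:qudit}
\ket{\psi_x}=\sqrt w\,\ket x\ket{\phi_x}+\sqrt{wt}\sum_{y\ne x}\ket y\ket{e_{xy}} .
\end{equation}
Here the $\ket{e_{xy}}$ are orthonormal and orthogonal to all the $\ket{\phi_x}$, and the $\ket{\phi_x}$ are unit vectors with $\langle\phi_x|\phi_{x'}\rangle=c$ for $x\ne x'$.
Indeed, \eqref{eq:qudit} gives
\[
\tr_E\ket{\psi_x}\bra{\psi_{x'}}=v\ket x\bra{x'}+\delta_{xx'}(1-v)I/d ,
\]
and these operators determine the vectors $\ket{\psi_x}$ up to an isometry on Eve's system.
Such isometries, even if they depend on the announced bases, do not change the entropies in \eqref{eq:nokey}.

Suppose that $c^2>t$.
Alice uses two letters of one basis.
Bob measures in that basis and publicly rejects every block containing any other letter.
The remaining blocks are described by \eqref{eq:form} with $\theta_{00}=\theta_{11}=1/(1+t)$ and $c_0=c$.
The direct part of Theorem~\ref{thm:main} gives a positive rate.

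Suppose now that $c^2\le t$, so that $t>0$.
By Lemma~\ref{lem:protocol}, it suffices to construct a decoupling signed measurement.
Choose unit vectors $\ket{\xi_0},\ket{\xi_1}\in\mathbb C^2$ with $\langle\xi_0|\xi_1\rangle=\sqrt c$.
Represent $\ket{\phi_x}$ in $(\mathbb C^2)^{\otimes d}$ as the product with $\ket{\xi_1}$ at position $x$ and $\ket{\xi_0}$ elsewhere.
These vectors have the required inner products.
On each factor, define
\[
N_0=I-\xi_1,\qquad N_1=I-\xi_0,\qquad N_*=\xi_0+\xi_1-I .
\]
As for \eqref{eq:M}, for each $b\in\{0,1\}$ the vectors $N_b\ket{\xi_b}$ and $N_*\ket{\xi_b}$ are orthogonal, with squared norms $1-c$ and $c$, and $N_{\bar b}\ket{\xi_b}=0$.
Hence the operators $N_{j_1}\otimes\dots\otimes N_{j_d}$, together with the projections $e_{xy}$, form a signed measurement on
\[
\mathcal H_E=(\mathbb C^2)^{\otimes d}\oplus\operatorname{span}\{\ket{e_{xy}}:x\ne y\}.
\]

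Process its outcome as follows.
\begin{enumerate}
\item If the outcome is a string containing the symbol $1$, output that string.
\item If it is a string without the symbol $1$, output the set $S$ of positions that carry $*$.
\item If it is $e_{xy}$, then with probability $1-c^2/t$ output the pair $(x,y)$.
Otherwise output a random set $S$ that contains $x$ and $y$, and contains each other letter independently with probability $c$.
\end{enumerate}
A string or a pair is output for at most one value of Alice's letter, so \eqref{eq:decouple} holds for these outputs.
A set $S$ is output only if Alice's letter $x$ lies in $S$.
For $x\in S$, the left-hand side of \eqref{eq:decouple} is
\[
w\,c^{|S|}(1-c)^{d-|S|}\ket x\bra x
+\sum_{y\in S\setminus\{x\}}wt\cdot\frac{c^2}{t}\,c^{|S|-2}(1-c)^{d-|S|}\ket y\bra y
=w\,c^{|S|}(1-c)^{d-|S|}\sum_{y\in S}\ket y\bra y .
\]
This does not depend on which $x\in S$ was sent, so \eqref{eq:decouple} holds for $S$ as well.
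Thus every protocol obeys \eqref{eq:nokey}, and the last step in the proof of Theorem~\ref{thm:main} excludes a key. \qed

\end{document}
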